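\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\cHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\newenvironment{aenumerate}{\begin{enumerate}[label={\textup{(\alph*)}}]}{\end{enumerate}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Mukai bundles and Markov slopes on Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

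\begin{abstract}
We extend Mukai's theorem on exceptional bundles on prime Fano threefolds of genus $g\ge 6$ to arbitrary rank and determinant. We classify the exceptional bundles whose restriction to a general curve section is semistable. They are indexed by an explicit infinite set of slopes, governed for $g\le 10$ by a Markov-type equation, and the Mukai bundles are among the first of them. These bundles bound the Chern classes of all stable sheaves, and they extend to Fano manifolds of coindex~$3$ of any dimension. The argument includes a new proof of Mukai's theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth prime Fano threefold of genus $g\ge 6$ over an algebraically closed field of characteristic zero. Thus $g\in\{6,7,8,9,10,12\}$, and
\[
\operatorname{Pic}(X)=\ZZ\cdot H,\qquad H=-K_X,\qquad H^3=2N,\qquad N:=g-1.
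\]
Mukai's theorem, announced in~\cite{Mu89} and proved by Bayer, Kuznetsov and Macr\`i in~\cite[Theorem~1.1]{BKM}, attaches to each factorization $g=rs$ with $r,s\ge 2$ a unique exceptional bundle $U_r$ of rank $r$ with $c_1(U_r)=K_X$ and $H^\bullet(X,U_r)=0$, whose dual is globally generated, has $r+s$ independent sections and no higher cohomology. This gives at most four bundles on each $X$, and none for $g=7$. In this paper we remove the restriction on the determinant.

\subsection{Markov slopes}

The slope of a sheaf of rank $r>0$ with $c_1=dH$ is $d/r$. For vectors $v=(r,d,s)$ and $v'=(r',d',s')$ in $\ZZ^3$ set
\[
(v,v'):=rs'+r's-2Ndd',\qquad Tv:=(r,\ d+r,\ s+2Nd+Nr).
\]
We call $v$ {\sf spherical} if $r>0$ and $(v,v)=2$, i.e., $rs=Nd^2+1$. A spherical vector is determined by its slope $d/r$, and it defines an involution $\sigma_v(u):=(u,v)v-u$.

Put $n=2$ for $g\le 10$ and $n=4$ for $g=12$. The {\sf initial helix} is the sequence $(v_i)_{i\in\ZZ}$ with $v_{i+n}=Tv_i$, with $v_0=(1,0,1)$, and with $v_1,\dots,v_{n-1}$ given by the table
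\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline
g&6&7&8&9&10&12\\ \hline
v_i&(2,1,3)&(5,2,5)&(2,1,4)&(3,1,3)&(2,1,5)&(4,1,3),\,(3,1,4),\,(2,1,6)\\ \hline
\kappa&0&2&1&2&2&\\ \hline
\end{array}
\]
The {\sf left} and {\sf right mutations} replace a pair $(v_i,v_{i+1})$ by $(\sigma_{v_i}v_{i+1},v_i)$ and by $(v_{i+1},\sigma_{v_{i+1}}v_i)$ respectively, and do the same to all its $T$-translates.

\begin{definition}
A {\sf helix} is a sequence obtained from the initial one by mutations and shifts of the index. Members of helices are {\sf Markov vectors}, and their slopes are {\sf Markov slopes}. Two of them are {\sf adjacent} if they are consecutive in some helix.
\end{definition}

There are infinitely many Markov slopes modulo $\ZZ$. If $g\le 10$ and $d/r<d'/r'$ are adjacent, then $r$, $r'$ and $\lambda=rd'-r'd$ satisfy
\begin{equation}\label{eq:markov}
r^2+\kappa rr'+r'^2+N\lambda^2=Nrr'\lambda,
\end{equation}
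and a mutation replaces $r$ or $r'$ by the other root of this equation. For instance, the following are Markov slopes:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{ll@{\qquad}ll}
g=6:&\frac12,\ \frac13,\ \frac27,\ \frac49,\ \frac5{14},\ \frac5{18};&
g=9:&\frac13,\ \frac2{11},\ \frac6{17},\ \frac{13}{41};\\
g=7:&\frac25,\ \frac3{11},\ \frac8{35},\ \frac{20}{49};&
g=10:&\frac12,\ \frac15,\ \frac6{13},\ \frac4{29},\ \frac7{34};\\
g=8:&\frac12,\ \frac14,\ \frac5{11},\ \frac3{16},\ \frac6{23};&
g=12:&\frac12,\ \frac13,\ \frac14,\ \frac25,\ \frac16.
\end{array}
\]

\subsection{Main theorems}

A sheaf $P$ on a polarized variety $Y$ is called {\sf ACM} if $H^i(Y,P(k))=0$ for $0<i<\dim Y$ and all $k$. A {\sf curve section} of $X$ is a smooth intersection of two members of $|H|$.

\begin{theorem}\label{thm:existence}
For every Markov slope $\mu=d/r$, written in lowest terms, there is a unique exceptional bundle $E_\mu$ of slope $\mu$ on $X$. It has rank $r$, the bundle $\cEnd(E_\mu)$ is ACM, and the restriction of $E_\mu$ to a general curve section is stable.

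If $\mu<\mu'$ are adjacent, with vectors $v$ and $v'$, then
\[
\Ext^\bullet(E_{\mu'},E_\mu)=0,\qquad \Ext^{>0}(E_\mu,E_{\mu'})=0,\qquad \dim\Hom(E_\mu,E_{\mu'})=(v,v'),
\]
and the evaluation map $\Hom(E_\mu,E_{\mu'})\otimes E_\mu\to E_{\mu'}$ is surjective.
\end{theorem}

If $g=rs$ with $r,s\ge2$, the slopes $0$ and $1/r$ become consecutive after at most two right mutations of the initial helix. Mukai's theorem is the case $(\mu,\mu')=(0,1/r)$, with $U_r=E_{1/r}^\vee$. The next result shows that the list of slopes in Theorem~\ref{thm:existence} is complete.

\begin{theorem}\label{thm:classification}
For a vector bundle $E$ on $X$ the following conditions are equivalent:
\begin{aenumerate}
\item $E\cong E_\mu$ for a Markov slope $\mu$;
\item $E$ is simple and $\cEnd(E)$ is ACM;
\item $E$ is exceptional and $\Ext^1(E,E(1))=0$;
\item $\chi(E,E)=1$ and the restriction of $E$ to a general curve section is semistable.
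\end{aenumerate}
\end{theorem}

We deduce this from an inequality which holds for all stable sheaves. Let $\psi$ be the $1$-periodic function with $\psi(t)=t(1-t)$ for $0\le t\le 1$.

\begin{theorem}\label{thm:inequality}
Let $E$ be a slope-stable torsion free sheaf on $X$ of rank $r$ and slope $\mu$. Then either $\chi(E,E)\le0$, or there is a Markov slope $\mu_0$, with denominator $r_0$, such that
\[
\frac{\chi(E,E)}{r^2}\le\frac1{r_0^2}-N\,\psi(\mu-\mu_0).
\]
\end{theorem}

For comparison, Bogomolov's inequality reads $\chi(E,E)\le r^2$. In Theorem~\ref{thm:inequality} equality holds for each $E_{\mu_0}$. Finally, the bundles $E_\mu$ extend to higher dimensions.

\begin{theorem}\label{thm:higher}
Let $Y$ be a smooth Fano variety of dimension $m\ge3$ with $\operatorname{Pic}(Y)=\ZZ\cdot H$, $-K_Y=(m-2)H$ and $H^m=2g-2$, where $g\ge6$. Taking the slope gives a bijection from the isomorphism classes of simple bundles $E$ on $Y$ with $\cEnd(E)$ ACM to the Markov slopes. Any $n(m-2)$ consecutive members of a helix give a strong exceptional collection on $Y$.
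\end{theorem}

In particular, $\mathrm{OGr}_+(5,10)$, $\mathrm{Gr}(2,6)$, $\mathrm{LGr}(3,6)$ and the adjoint variety of $\mathbf G_2$ carry infinitely many such collections up to twist. Singular linear sections are discussed in Remark~\ref{rem:singular}.

\subsection{The argument}

We represent a sheaf by a point of the affine plane. The sheaves with $\chi(E,E)>0$ land in a convex region which is a model of the hyperbolic plane. A helix is the set of vertices of a convex polygon there, and a degree computation on a modular curve shows that this polygon contains no other spherical vector. On the other hand, a non-split extension of two stable sheaves has a stable factor on or above the segment joining them. Polygons containing no stable sheaves except at their vertices therefore produce exceptional collections.

The same observation shows that every stable sheaf with $\chi(E,E)>0$ is dominated by an exceptional bundle. Applied to a Lazarsfeld bundle on $X$, this proves Mukai's theorem, with no use of pencils or of Brill--Noether theory. For the converse, a descent shows that a counterexample to Theorem~\ref{thm:inequality} would add a vertex to the polygon of some helix. Riemann--Roch rules out an exceptional collection of that length.

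\subsection{Further generalizations}

One would like to know that \emph{every} exceptional bundle on $X$ is some $E_\mu$, i.e., that the vanishing in Theorem~\ref{thm:classification}(c) is automatic. We do not prove this. Our results only show that any other exceptional bundle $E$ would be unstable on every curve section, would have $\dim\Ext^1(E,E(1))\ge g-2$, and would have slope $\mu$ in one of the intervals $N\psi(\mu-\mu_0)<r_0^{-2}$.

\subsection{Earlier work}

Mukai's theorem has been extended to factorial terminal singularities and to higher dimensions in~\cite{BKM,BKM2}, and to positive characteristic for $g\ge8$ by Tanaka~\cite{Ta}. These results concern the slopes $\pm1/r$ and Mukai's rank~$5$ bundle in genus~$7$; for the exceptionality of the latter see~\cite{Ku}.

Producing exceptional \emph{objects} from these bundles by mutations is formal. For $g=12$, where helices are full, the objects are known to be bundles by~\cite{BP}, and full exceptional collections are classified in~\cite{No,Po,NV}. Polishchuk~\cite{Po} proved that exceptional sheaves on $X$ are locally free and stable, and that those satisfying Theorem~\ref{thm:classification}(c) are determined by their numerical class; our proof of uniqueness is his. The main new content here is the case $g\le10$, where there is no full exceptional collection. In the language of~\cite{IW}, condition~(b) says that $E$ gives a modifying module on the cone over $X$, and our mutations are analogous to the mutations studied there.

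The model for our theorems is the description of exceptional bundles on $\mathbb P^2$ by Dr\'ezet--Le Potier~\cite{DL} and Rudakov~\cite{Ru}. Proposition~\ref{prop:dominate} is an elementary version of Li's minimal discriminant argument~\cite{Li}, which gave the first improvement of Bogomolov's inequality on these threefolds. Section~\ref{sec:k3} is inspired by the wall-crossing arguments of~\cite{Fe,CNY} and by the analysis of unstable extensions in~\cite[\S4]{BKM}. The role of the Fricke group is known from~\cite{Go,BB}, and the descent was suggested by McShane's gaps~\cite{Mc}.

\subsection{Notation and conventions}\label{ss:notation}

By the Lefschetz principle and the rigidity of exceptional bundles, we may work over $\mathbb C$. Stability always means slope stability. The class $H$ is very ample, and a very general $S\in|H|$ is a K3 surface with $\operatorname{Pic}(S)=\ZZ\cdot H$, see~\cite[Lemma~5.2]{BKM}. The letter $S$ always denotes such a surface.

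For a sheaf $F$ on $S$ of rank $r$ with $c_1(F)=dH$ we write $v(F)=(r,d,\chi(F)-r)$. For a sheaf $E$ on $X$ we let $v(E)$ be the vector of its derived restriction to $S$. Then $v(E(1))=Tv(E)$, and Riemann--Roch and Serre duality give
\begin{equation}\label{eq:rr}
\chi_S(F,F')=(v(F),v(F')),\qquad \chi_X(E,E')+\chi_X(E',E)=(v(E),v(E')).
\end{equation}
We use the following standard facts.
\begin{itemize}
\item A spherical (i.e., simple and rigid) bundle on $S$ is stable, and a stable sheaf on $S$ with $(v,v)>0$ is a spherical bundle \cite[Propositions~3.3 and~3.14]{Mu87}.
\item Each spherical vector $v$ is the vector of a unique spherical bundle $F_v$ on $S$. Existence is due to Kuleshov, see~\cite[Theorem~10.2.7]{Hu}, and uniqueness follows from stability and~\eqref{eq:rr}.
\item An exceptional sheaf on $X$ is a stable vector bundle, and its restriction to $S$ is spherical~\cite{Po}.
\item A stable sheaf of rank $r$ on $X$ satisfies Bogomolov's inequality $(v,v)\le2r^2$, see~\cite[Theorem~7.3.1]{HL}.
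\end{itemize}

\section{Helices and hyperbolic geometry}

This section is purely numerical.

\subsection{Spherical points}

To a vector $v=(r,d,s)$ with $r>0$ we attach the point $(\mu,q):=(d/r,\,s/Nr)$ of $\RR^2$. We use the same letter for the vector and the point, and the words ``above'' and ``below'' refer to the coordinate $q$. Put $\eta:=q-\mu^2$. Then
\begin{equation}\label{eq:pairing}
(v,v')=Nrr'\big(\eta+\eta'+(\mu-\mu')^2\big).
\end{equation}
A spherical vector has $\eta=1/Nr^2$. Hence only finitely many spherical points have slope in a given bounded interval and $\eta$ greater than a given positive number.

The function $\eta$ is concave, so $\HH:=\{\eta>0\}$ is convex. It is the projective model of the hyperbolic plane, and we identify it with the upper half-plane by $\zeta=\mu+i\sqrt\eta$. Straight lines correspond to geodesics, and $T$ acts by $\zeta\mapsto\zeta+1$. The involution $\sigma_v$ is the half-turn about~$v$:
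\[
\sigma_v(\zeta)=\mu(v)-\frac{\eta(v)}{\zeta-\mu(v)}=\frac{Nd\,\zeta-s}{Nr\,\zeta-Nd}.
\]
Thus $T$ and all $\sigma_v$ belong to the Fricke group $\Gamma$, generated by $\Gamma_0(N)$ and $\zeta\mapsto-1/N\zeta$. The stabilizer of $\infty$ in $\Gamma$ is generated by $T$, and a fraction in the orbit of $\infty$ has denominator divisible by $N$ or prime to $N$.

For points $z,z'$ with $\mu(z)<\mu(z')$, let $\Delta(z,z')$ be the set of points lying on or vertically above the segment $[z,z']$. We say that $z'$ {\sf dominates} $z$ if
\begin{equation}\label{eq:dom}
\eta(z)+\psi(\mu(z)-\mu(z'))\le\eta(z').
\end{equation}
This means that some $T$-translate of $z'$ lies in $\Delta(z,Tz)$. Domination is transitive, because $\psi$ is subadditive.

\begin{lemma}\label{lem:theta}
Let $v,v'$ be spherical with $0<t:=\mu'-\mu<1$. Put
\[
\lambda:=rr't,\qquad\lambda':=rr'(1-t),\qquad\theta=\theta(v,v'):=Nrr'(\eta+\eta'-\psi(t)).
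\]
These numbers are integers, and
\begin{equation}\label{eq:theta}
(v,v')=N\lambda+\theta,\qquad(v',Tv)=N\lambda'+\theta,\qquad N\lambda\lambda'=r^2+r'^2-\theta rr'.
\end{equation}
One of $v,v'$ dominates the other if and only if $\theta>0$, and in that case~\eqref{eq:dom} is strict.
\end{lemma}

\begin{proof}
The identities follow from~\eqref{eq:pairing} and $\eta=1/Nr^2$, and the first one shows that $\theta\in\ZZ$. Domination clearly implies $\theta>0$.

Conversely, let $\theta\ge1$ and, say, $r\ge r'$. The positive integers $\lambda,\lambda'$ have sum $rr'$, so $N\lambda\lambda'\ge5(rr'-1)\ge\frac52rr'$. If $r\le2r'$, the last identity gives $N\lambda\lambda'\le\frac32rr'$, a contradiction. Hence $r>2r'$, and $\eta+\eta'-\psi(t)\ge1/Nrr'>2\eta$.
\end{proof}

\subsection{The polygon of a helix}

For a helix $(v_i)$ we abbreviate $\mu(v_i)$, $\eta(v_i)$, $\sigma_{v_i}$ to $\mu_i$, $\eta_i$, $\sigma_i$, and we let $\ell_i$ be the line through $v_i$ and $v_{i+1}$.

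\begin{lemma}\label{lem:convex}
Every helix has the following properties.
\begin{aenumerate}
\item The slopes $\mu_i$ increase, and the $v_i$ are the vertices of a strictly convex broken line.
\item If $g\le10$, then $\theta(v_i,v_{i+1})=-\kappa$. If $g=12$, then $\sigma_i\sigma_{i+1}\sigma_{i+2}\sigma_{i+3}=T^{-1}$.
\item The lines $\ell_{i-1}$ and $\ell_{i+1}$ do not meet in $\HH$. Consequently, each point of $\ell_{i+1}\cap\HH$ to the left of $v_{i+1}$ lies strictly above $\ell_{i-1}$ and strictly below $\ell_i$, and has slope greater than $\mu_i$. The mirror statement holds for $\ell_{i-1}$.
\end{aenumerate}
\end{lemma}

\begin{proof}
Note that (b) for one $i$ implies (b) for all $i$. For the initial helices, $N$ times the gradients of $\ell_0,\dots,\ell_n$ are
\[
(1,9,11),\ \ (0,10,12),\ \ (2,12,16),\ \ (0,12,16),\ \ (3,15,21),\ \ (-1,7,10,18,21),
\]
which gives (a). For $g\le10$, property (b) is the equality $r+s-Nd=-\kappa$ for $v_1$. For $g=12$, the matrices of $\sigma_0\sigma_1$ and $\sigma_2\sigma_3$ are $\left(\begin{smallmatrix}-4&1\\11&-3\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}3&-2\\11&-7\end{smallmatrix}\right)$, and their product represents $T^{-1}$.

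Next we show that (a) and (b) imply (c). Let $g\le10$ and $t=\mu_{i+1}-\mu_i$. Solving the quadratic equation $\eta=0$ on $\ell_i$, we find that the slopes of the points of $\ell_i\cap\HH$ fill an interval of length
\[
t^{-1}\sqrt{(t^2+\eta_i+\eta_{i+1})^2-4\eta_i\eta_{i+1}}.
\]
This is less than $1$, since $\theta\le0$ means $t^2+\eta_i+\eta_{i+1}\le t$. So $\ell_i$ and $\ell_{i+2}=T\ell_i$ do not meet in $\HH$. Now let $g=12$, and suppose that $\ell_{i-1}$ and $\ell_{i+1}$ meet at a point of $\HH$. Let $\sigma$ be the half-turn about it. Then $\sigma_{i-1}\sigma_i=\sigma'\sigma$ and $\sigma_{i+1}\sigma_{i+2}=\sigma\sigma''$ for some half-turns $\sigma',\sigma''$. This gives $T^{-1}=\sigma'\sigma''$, but a product of two half-turns is never parabolic. The rest of (c) follows from (a) and the connectedness of $\ell_{i+1}\cap\HH$.

It remains to see that mutations preserve (a) and (b). By symmetry, consider the left mutation of $(v_1,v_2)$, and put $c=\sigma_1v_2$. By (c), inserting $c$ between $v_0$ and $v_1$ periodically gives a convex broken line, strictly convex except at the translates of $v_1$. Deleting the translates of $v_2$ then gives (a). The mutation preserves the pairing of the two vectors, the number $\lambda$, and the product $\sigma_1\sigma_2$. This gives (b).
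\end{proof}

Equation~\eqref{eq:markov} follows from (b) and~\eqref{eq:theta}. The {\sf polygon} of a helix is the convex set $P:=\bigcup_i\Delta(v_i,v_{i+1})\subset\HH$.

\begin{proposition}\label{prop:empty}
The only spherical points in the polygon of a helix are its vertices. In particular, a Markov vector is dominated by no spherical vector other than its translates.
\end{proposition}

\begin{proof}
We first construct points $p_i$, each lying in $\HH$ or at a cusp of $\Gamma$ not equivalent to $\infty$, such that
\begin{equation}\label{eq:pi}
p_i=\sigma_ip_{i-1},\qquad p_{i+n}=Tp_i,\qquad\mu_i<\mu(p_i)<\mu_{i+1},\qquad p_i\text{ is strictly below }\ell_i.
\end{equation}

Let $g=12$, and let $Q_i$ be the convex hull of $v_i$, $v_{i+1}$, $\sigma_{i+1}v_{i+2}$ and $\sigma_iv_{i-1}$. By Lemma~\ref{lem:convex}(b) we have $\sigma_iQ_{i-1}=Q_i$. Choose $p_0$ in the interior of $Q_0$, and define the other $p_i$ by the first equation in~\eqref{eq:pi}. The remaining properties follow from Lemma~\ref{lem:convex}(b),(c).

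Let $g\le10$, and put $\rho_i:=\sigma_{i+1}T\sigma_i$. Write $t=\mu_{i+1}-\mu_i$ and $\psi=\psi(t)$, and shift the coordinate $\zeta$ so that $\mu_i=0$. The fixed points of $\rho_i$ are the roots of
\begin{equation}\label{eq:R}
R(\zeta):=(1-t)\zeta^2-(\psi+\eta_i-\eta_{i+1})\zeta+t\eta_i .
\end{equation}
The discriminant of $R$ is $\eta_i\eta_{i+1}(\kappa^2-4)\le0$, so $\rho_i$ has a unique fixed point $p_i$ in the closed upper half-plane. The two equations in~\eqref{eq:pi} hold because $\rho_i=\sigma_i\rho_{i-1}\sigma_i$ and $\rho_{i+2}=T\rho_iT^{-1}$. The real part of $p_i$ is $ut$, where $u=(\psi+\eta_i-\eta_{i+1})/2\psi$. Since $\psi\ge\eta_i+\eta_{i+1}$, we have $\eta_i/\psi\le u<1$, and
\[
q(p_i)=|p_i|^2=t^2\eta_i/\psi\le ut^2<(1-u)\eta_i+u(t^2+\eta_{i+1}).
\]
This proves~\eqref{eq:pi}. The points $p_i$ are cusps only if $\kappa=2$. Their common $\Gamma$-orbit is unchanged by mutations, because $\rho_i$ is conjugate to $T\sigma_i\sigma_{i+1}$. For the initial helices with $N=6,8,9$ we find $p_0=\frac13,\frac14,\frac13$, and none of these is equivalent to $\infty$.

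Now let $D$ be the union of the hyperbolic triangles with vertices $\infty,p_{i-1},p_i$ for $1\le i\le n$, with the ideal vertices included. Glue the two vertical sides of $D$ by $T$, and fold each side $[p_{i-1},p_i]$ onto itself by $\sigma_i$. We obtain a compact surface $\Sigma$ with a continuous map to the compactified curve $\overline{\HH/\Gamma}$. This map is a local homeomorphism outside a finite set, so it is a covering over the complement of a finite set. The only point of $\Sigma$ over the cusp $\infty$ is the vertex $\infty$, and the map is injective near it. Hence the degree is~$1$.

By~\eqref{eq:pi}, a point $v\in P$ which is not a vertex of $P$ lies in the interior of $\bigcup_kT^kD$. If $v$ were spherical, then for general $z$ near $v$ the points $z$ and $\sigma_vz$ would give two points of $\Sigma$ with the same image. This proves the first claim. The second follows, because $\Delta(v_i,Tv_i)\subset P$ contains no vertex other than $v_i$ and $Tv_i$.
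\end{proof}

\subsection{Ears}

An {\sf ear} of a helix is the set of points of $\HH$ lying, for a given $i$, strictly below $\ell_i$ and strictly above $\ell_{i-1}$ and $\ell_{i+1}$. If we insert a point of an ear periodically into the helix, the broken line stays strictly convex.

\begin{proposition}\label{prop:descent}
Let $z$ be a spherical vector which is not Markov and is not dominated by a Markov vector. Then $z$ lies in an ear of some helix.
\end{proposition}

\begin{proof}
Put $x=\mu(z)$; this is not a Markov slope. By Proposition~\ref{prop:empty}, $z$ dominates no Markov vector. So Lemma~\ref{lem:theta} gives
\begin{equation}\label{eq:outside}
\psi(\mu(b)-x)>\eta(b)\qquad\text{for every Markov vector }b.
\end{equation}
Suppose that $z$ lies in no ear. We construct an infinite sequence of helices, always indexed so that $\mu_0<x<\mu_1$.

Given a helix, $z$ is strictly below $\ell_0$ by Proposition~\ref{prop:empty}. Hence it is on or below $\ell_1$ or $\ell_{-1}$. Consider the first case, and call $v_1$ the \emph{pivot}; the second case is the mirror image, with pivot $v_0$. The geodesic $\ell_1\cap\HH$ contains a point $z^+$ of slope $x$ with $\eta(z^+)\ge\eta(z)$. Repeated left mutations of $(v_1,v_2)$ move this pair to the left along the geodesic, in steps of constant length. We stop when $z^+$ lies between the two points, and this gives the next helix. By Lemma~\ref{lem:convex}(c), the new $\mu_0$ is larger than the old one. The new $\mu_1$ is smaller than the old one, unless a single mutation was used, in which case $v_1$ is unchanged.

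We claim that if the pivot has $\eta<\eta(z)$, then the sum of the ranks over a period decreases. Let $\tau$ be the arc length on $\ell_1\cap\HH$, increasing to the right and vanishing where $\eta$ is maximal. Then $\eta^{-1/2}$ is proportional to $\cosh\tau$. So for two spherical points at distance $\delta$ with midpoint $\tau$, the sum of the ranks is proportional to $\cosh(\delta/2)\cosh\tau$. Our assumption gives $|\tau(z^+)|<\tau(v_1)$. The old midpoint is $\tau(v_1)+\delta/2$, while the new one is within $\delta/2$ of $\tau(z^+)$. The claim follows.

Thus infinitely many steps have a pivot with $\eta\ge\eta(z)$. The intervals $[\mu_0,\mu_1]$ are nested, so only finitely many such pivots are possible, and some $b$ occurs infinitely often. By symmetry assume $\mu(b)>x$. From some step on we have $v_1=b$, and then every step is a single left mutation with pivot $b$. The successive values $a_1,a_2,\dots$ of $v_0$ then satisfy $a_{j+n-1}=\sigma_bTa_j$. Their slopes increase strictly to a limit $y\le x$, and therefore $\eta(a_j)\to0$. So the real number $y$ is fixed by $\sigma_bT$, which means
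\[
\psi(\mu(b)-y)=\eta(b).
\]
On the other hand, the function $\psi(\mu(b)-\,\cdot\,)$ is concave on the interval $[\mu(a_1),x]$, which contains $y$. It exceeds $\eta(b)$ at $x$ by~\eqref{eq:outside}, and at $\mu(a_1)$ by Proposition~\ref{prop:empty} and Lemma~\ref{lem:theta}. This is a contradiction.
\end{proof}

\section{Spherical bundles on K3 surfaces}\label{sec:k3}

In this section we translate the position of spherical points into statements about $\Ext$-groups.

\subsection{Stable factors}

The {\sf stable factors} of a torsion free sheaf $W$ are the torsion free stable quotients of a filtration refining its Harder--Narasimhan filtration. The point of $W$ is a convex combination, with positive weights, of their points. Hence:
\begin{itemize}
\item[$(*)$] if $W$ lies on or above a non-vertical line and no stable factor lies strictly above it, then all stable factors lie on the line.
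\end{itemize}
Taking the reflexive hull preserves stability and can only move a point vertically upwards.

\begin{lemma}\label{lem:ext}
Let $A,B$ be stable reflexive sheaves, both on $S$ or both on $X$, with $\mu(A)<\mu(B)$. Let $0\to A\to W\to B\to0$ be a non-split extension. Then the reflexive hull of some stable factor of $W$ has its point in $\Delta(v(A),v(B))\setminus\{v(A),v(B)\}$.
\end{lemma}

\begin{proof}
The stable factors have slopes in $[\mu(A),\mu(B)]$. If the claim fails, $(*)$ shows that they all have slope $\mu(A)$ or $\mu(B)$. Comparing degrees, we see that the maximal destabilizing subsheaf $B'\subset W$ has the rank and slope of $B$. A nonzero kernel of $B'\to B$ would be a subsheaf of $A$ of slope $\mu(B)$. So $B'\to B$ is injective, hence an isomorphism in codimension~$1$. Since $B'$ is saturated in the reflexive sheaf $W$, it is reflexive. Thus $B'\to B$ is an isomorphism, and the extension splits.
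\end{proof}

\begin{lemma}\label{lem:complex}
Let $F,G,B$ be spherical bundles on $S$ with $\mu(F)<\mu(G)<\mu(B)$, and let $\ell$ be the line through $v(F)$ and $v(G)$. Assume that over the interval $[\mu(F),\mu(B)]$ this line lies in $\HH$ and has no spherical point strictly above it. Let
\[
F\xrightarrow{\ \alpha\ }G^{\oplus m}\xrightarrow{\ \beta\ }B
\]
be a complex. Then there is a saturated subsheaf $K\subset G^{\oplus m}$ with $\operatorname{Im}\alpha\subset K\subset\operatorname{Ker}\beta$ such that the stable factors of $K$ and of $G^{\oplus m}/K$ are spherical bundles lying on $\ell$, with slopes in $[\mu(F),\mu(G)]$ and in $[\mu(G),\mu(B)]$ respectively.
\end{lemma}

\begin{proof}
Let $K$ be the part of the Harder--Narasimhan filtration of $\operatorname{Ker}\beta$ with slopes $\ge\mu(F)$. It contains $\operatorname{Im}\alpha$. The sheaf $G^{\oplus m}/K$ is an extension of a subsheaf of $B$ by $\operatorname{Ker}\beta/K$, so it is torsion free with slopes $\le\mu(B)$. The other bounds on the slopes follow from the semistability of $G^{\oplus m}$. A stable sheaf with point in $\HH$ is a spherical bundle, so we conclude by applying $(*)$ to $K\oplus G^{\oplus m}/K$.
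\end{proof}

\subsection{Markov vectors}

\begin{proposition}\label{prop:k3}
Let $(v_i)$ be a helix, and put $F_i:=F_{v_i}$.
\begin{aenumerate}
\item The bundle $\cHom(F_i,F_j)$ is ACM for all $i,j$.
\item The evaluation map $\Hom(F_i,F_{i+1})\otimes F_i\to F_{i+1}$ is surjective, with kernel $F_c$, where $c=\sigma_iv_{i+1}$.
\item The restriction of $F_i$ to any smooth curve $C\in|H|_S|$ is stable.
\end{aenumerate}
\end{proposition}

\begin{proof}
(a) For $i<j$, the only spherical points of $\Delta(v_i,v_j)$ are $v_i$ and $v_j$, by Proposition~\ref{prop:empty}. So $\Ext^1(F_j,F_i)=0$ by Lemma~\ref{lem:ext}. Serre duality and rigidity give the same for all $i,j$, and $F_{j+n}=F_j(1)$.

(b) Take $i=1$ and $V=\Hom(F_1,F_2)$. By (a) we have $\dim V=m:=(v_1,v_2)$. Moreover, $c+v_2=mv_1$, $(c,v_1)=m$ and $(c,v_2)=m^2-2$. By Proposition~\ref{prop:empty} for the helix and for its mutation, the only spherical points of $\Delta(c,v_2)$ are the collinear points $c,v_1,v_2$. Consider the composition map
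\[
\Hom(F_c,F_1)\otimes V\to\Hom(F_c,F_2).
\]

Suppose it is not injective. Then we have a complex $F_c\to V\otimes F_1\to F_2$ with nonzero first map; let $K$ be given by Lemma~\ref{lem:complex}. As $K$ is contained in the kernel of the evaluation map, $\Hom(F_1,K)=0$. So all stable factors of $K$ are $F_c$, and $v(K)=ac$ with $a\ge1$. The quotient has vector $av_2-(a-1)mv_1$, and its stable factors are among $F_1,F_2$. Therefore $a=1$, $K\cong F_c$, and the quotient is isomorphic to $F_2$. Its map to $F_2$ is nonzero, hence an isomorphism, as required.

Suppose the composition map is injective. Then $\dim\Hom(F_c,F_2)\ge m^2>\chi(F_c,F_2)$, so there is a non-split extension $0\to F_c\to W\to F_2\to0$. By $(*)$, the stable factors of $W$ are among $F_c,F_1,F_2$. If $F_2$ occurred, it would be a subsheaf of $W$ and would split the extension. Since $v(W)=mv_1$, the bundle $F_c$ does not occur either, and $W\cong F_1^{\oplus m}$ by rigidity. The surjection $W\to F_2$ is the evaluation map, because $\Hom(F_1,F_c)=0$.

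(c) Write $F=F_i$ and $v=v_i=(r,d,s)$. Let $B$ be a quotient bundle of $F|_C$ of rank $0<\rho<r$ whose slope is at most that of $F|_C$. Let $F'$ be the kernel of $F\to B$. Then $F(-1)\subset F'\subset F$, and
\[
v(F')=(1-\tfrac\rho r)\,v+\tfrac\rho r\,T^{-1}v+(0,0,\epsilon)\qquad\text{with }\epsilon\ge0.
\]
By $(*)$ and Proposition~\ref{prop:empty}, every stable factor of $F'$ is $F$ or $F(-1)$. This is impossible, since $F'$ has rank $r$ and slope $\mu(F)-\rho/r$.
\end{proof}

\subsection{Dominated vectors}

\begin{proposition}\label{prop:dominated}
Let $v$ be a spherical vector dominated by a spherical vector which is not a translate of $v$, and put $F=F_v$. Then $\dim\Ext^1(F,F(1))\ge N-1$, and $F|_C$ is not semistable for any smooth curve $C\in|H|_S|$.
\end{proposition}

\begin{proof}
The spherical points of $\Delta(v,Tv)$ other than $v$ and $Tv$ form a nonempty finite set. By Lemma~\ref{lem:theta} they lie strictly above the segment $[v,Tv]$. Among those for which the line joining them to $v$ has the largest gradient, let $v'$ be the rightmost. Put $G=F_{v'}$. We claim that the composition map
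\[
\Hom(F,G)\otimes\Hom(G,F(1))\to\Hom(F,F(1))
\]
is injective. An element of its kernel is a complex $F\xrightarrow{\alpha}G^{\oplus m}\xrightarrow{\beta}F(1)$ in which the components of $\alpha$ form a basis of $\Hom(F,G)$. Let $K$ be given by Lemma~\ref{lem:complex}. By the choice of $v'$, all stable factors of $G^{\oplus m}/K$ are $G$, so this quotient is a direct sum of copies of $G$. It is zero, because $F$ maps to it by zero and the components of $\alpha$ are independent. Thus $\beta=0$.

By stability, $\Ext^2$ from a spherical bundle to one of larger slope vanishes. Hence the claim and~\eqref{eq:theta} give
\begin{align*}
\dim\Ext^1(F,F(1))&\ge(v,v')(v',Tv)-(v,Tv)\\
&=N(r^2+r'^2)+\theta^2-(Nr^2+2)\ \ge\ N-1.
\end{align*}
By Serre duality and the rigidity of $F$, we obtain
\[
\dim\End(F|_C)=1+\dim\Ext^1(F,F(-1))\ge N\ge5.
\]
But $F|_C$ has degree $2Nd$, and $\gcd(r,2Nd)\le2$. If it were semistable, it would have at most two stable factors, and so $\dim\End(F|_C)\le4$.
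\end{proof}

\section{Exceptional bundles on Fano threefolds}

In this section we prove Theorems~\ref{thm:existence}, \ref{thm:classification} and~\ref{thm:inequality}. We call a vector {\sf realized} if it is the vector of an exceptional bundle on $X$. Realized vectors are spherical.

\subsection{From stable sheaves to exceptional bundles}

\begin{proposition}\label{prop:dominate}
Every stable reflexive sheaf $E$ on $X$ with $\eta(E)>0$ is dominated by a realized vector.
\end{proposition}

\begin{proof}
We use induction on $\delta(E):=r^2(1-N\eta)=r^2-\chi(E,E)$, which is a nonnegative integer by Bogomolov's inequality.

Suppose $\Ext^1(E,E(-1))=0$. Then $\Ext^2(E,E)=0$ by Serre duality. By stability, $E$ is simple and $\Ext^3(E,E)=0$. As $\chi(E,E)>0$, the sheaf $E$ is exceptional, and we are done.

Otherwise apply Lemma~\ref{lem:ext} to a non-split extension $W$ of $E$ by $E(-1)$. We obtain a stable reflexive sheaf $E'$, of rank $r'$, which dominates $E$. Let $t\in[0,\frac12]$ be the distance from $\mu(E')$ to the nearer end of $[\mu(E)-1,\mu(E)]$. Then $\eta(E')\ge\eta(E)+t(1-t)$, with strict inequality if $t=0$. The distances from the slopes of the stable factors of $W$ to either end of the interval, weighted by the ranks, add up to $r$. Hence $r'(1-t)\le r$. Writing $a=\frac1N-\eta(E)\le\frac15$, we get
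\[
\delta(E')\le Nr^2\,\frac{a-t(1-t)}{(1-t)^2}\le Nr^2a=\delta(E).
\]
The first inequality is strict if $t=0$. The second is strict if $t>0$, because $a(2-t)<1-t$. So the induction hypothesis applies to $E'$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{lemma}\label{lem:acm}
Let $Y$ be a smooth projective variety of dimension $\ge3$, polarized by a smooth ample divisor $Y'$. Let $P$ be a reflexive sheaf on $Y$, locally free along $Y'$, such that $P|_{Y'}$ is ACM. Then $P$ is an ACM vector bundle, and the sections of all twists of $P|_{Y'}$ lift to $Y$.
\end{lemma}

\begin{proof}
The map $H^i(P(k-1))\to H^i(P(k))$ is surjective for $i=1$ and injective for $2\le i<\dim Y$. We have $H^1(P(k))=0$ for $k\ll0$ by reflexivity, and $H^{>0}(P(k))=0$ for $k\gg0$. So $P$ is ACM. Therefore sections lift, and $P$ is Cohen--Macaulay, hence locally free.
\end{proof}

\begin{lemma}\label{lem:mutation}
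\textup{(a)} Let $v$ be a Markov vector. Up to isomorphism there is at most one bundle $E$ on $X$ with $E|_S\cong F_v$, and $\cEnd(E)$ is ACM.

\textup{(b)} Let $v_1,v_2$ be consecutive in a helix and realized by $E_1,E_2$. Then this pair has the properties listed in the second part of Theorem~\textup{\ref{thm:existence}}, and $\sigma_1v_2$ and $\sigma_2v_1$ are realized.
\end{lemma}

\begin{proof}
(a) For two such bundles $E,E'$, Proposition~\ref{prop:k3}(a) and Lemma~\ref{lem:acm} show that $\cHom(E,E')$ is ACM and that an isomorphism over $S$ lifts to $X$. The determinant of the lift is a nonzero constant.

(b) In the same way, all $\cHom(E_i,E_j)$ are ACM. Since $\mu_1<\mu_2<\mu_1+1$, stability and Serre duality give $\Ext^\bullet(E_2,E_1)=0$ and $\Ext^{>0}(E_1,E_2)=0$. Moreover, $V:=\Hom(E_1,E_2)$ restricts isomorphically to $\Hom(F_1,F_2)$. Consider the map of graded modules
\[
V\otimes\bigoplus\nolimits_k\Hom(E_1,E_1(k))\to\bigoplus\nolimits_k\Hom(E_1,E_2(k)).
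\]
Modulo the equation of $S$ it becomes the analogous map on $S$. The latter is surjective by Proposition~\ref{prop:k3}(b), because $\cHom(F_1,F_c)$ is ACM for $c=\sigma_1v_2$. By Nakayama's lemma the map on $X$ is surjective, and hence so is $V\otimes E_1\to E_2$. Its kernel is a vector bundle and is a shift of the left mutation of $E_2$ through $E_1$. So it is exceptional and realizes $\sigma_1v_2$.

We have used only the convexity of helices and Proposition~\ref{prop:empty}, and both are preserved by the reflection $\mu\mapsto-\mu$. So the same argument for $(E_2^\vee,E_1^\vee)$ shows that $\sigma_2v_1$ is realized.
\end{proof}

The next result gives Mukai's theorem. Its proof uses Lazarsfeld's construction~\cite{La}, which in~\cite{BKM} is applied to a rank one sheaf on a special anticanonical divisor. Here we apply it to a spherical bundle on a very general one.

\begin{proposition}\label{prop:initial}
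All members of the initial helix are realized.
\end{proposition}

\begin{proof}
Let $v=(r,d,s)$ be the vector $v_1$ of the initial helix if $g\le10$, and either of $(3,1,4)$, $(2,1,6)$ if $g=12$. It is adjacent to $o=(1,0,1)$, which is realized by $\cO_X$. Put $c=\sigma_ov=(s,-d,r)$. It suffices to show that $v$ or $c$ is realized. Indeed, Lemma~\ref{lem:mutation}(b) then shows that both are, and for $g=12$ the remaining vector $(4,1,3)$ is dual to $(4,-1,3)$.

By Proposition~\ref{prop:k3}(b), $F_v$ is globally generated. Define a vector bundle $L$ on $X$ by
\[
0\to L(-1)\to H^0(S,F_v)\otimes\cO_X\to F_v\to0.
\]
Restricting to $S$ gives an exact sequence $0\to F_v\to L|_S\to F_c(1)\to0$. Note that $d/r<1-d/s$. Saturated subsheaves of $L$ and $L^\vee$ restrict to subsheaves on $S$, so the stable factors of $L$ have slopes in $[d/r,1-d/s]$. The reflexive hull of one of them therefore has its point $z$ in $\Delta(v,Tc)$.

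The periodic broken line through $c,o,v,Tc$ is convex, by the proof of Lemma~\ref{lem:convex}, so the region above it contains $\Delta(z,Tz)$. By Proposition~\ref{prop:dominate}, $z$ is dominated by a realized vector $u\in\Delta(c,v)\cup\Delta(v,Tc)$. The concavity of $\eta$ shows that $u$ has rank at most $s$. Also $\psi(\mu(z))\ge\psi(d/s)>1/N$, so $u\ne o$.

By Proposition~\ref{prop:empty}, the only spherical points of $\Delta(c,v)$ are $c,o,v$. Next consider spherical vectors of rank at most $s$ with slope in the open interval $(d/r,1-d/s)$. For $g\le10$ there are none. For $g=12$ they are $(2,1,6)$ and $(3,2,15)$ if $v=(3,1,4)$, and $(5,3,20)$, $(3,2,15)$ and $(4,3,25)$ if $v=(2,1,6)$. All of these lie strictly below the segment $[v,Tc]$. Hence $u$ is $c$, $v$ or $Tc$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:existence}}]
By Proposition~\ref{prop:initial} and Lemma~\ref{lem:mutation}(b), every Markov vector is realized. An exceptional bundle of slope $\mu$ restricts to the spherical bundle of slope $\mu$, so uniqueness follows from Lemma~\ref{lem:mutation}(a). The other properties are given by Lemma~\ref{lem:mutation} and by Proposition~\ref{prop:k3}(c), together with the openness of stability.
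\end{proof}

\subsection{Classification}

\begin{proposition}\label{prop:ear}
No stable reflexive sheaf on $X$ has its point in an ear of a helix.
\end{proposition}

\begin{proof}
Suppose such a point $z$ lies in the ear between $v_0$ and $v_1$. Let $P_z$ be the convex polygon obtained from $P$ by attaching the translates of the triangle $v_0zv_1$. If a point $z'\in P_z$ is dominated by $u$, then $u\in P_z$. If moreover $u$ is a vertex of $P_z$, then $z'$ is a translate of $u$.

So by Propositions~\ref{prop:dominate} and~\ref{prop:empty}, the triangle contains a realized vector not lying on $\ell_0$. There are finitely many of these, and we replace $z$ by one closest to $\ell_0$. Now the realized vectors in $P_z$ are exactly its vertices. By Proposition~\ref{prop:dominate} again, every stable reflexive sheaf with point in $P_z$ lies at a vertex.

Let $A,B$ be exceptional bundles at vertices of $P_z$ with $\mu(A)<\mu(B)<\mu(A)+1$. Lemma~\ref{lem:ext} gives $\Ext^1(B,A)=0$ and $\Ext^2(B,A)=\Ext^1(A(1),B)^\vee=0$. The groups $\Hom(B,A)$ and $\Ext^3(B,A)$ vanish by stability. Thus any $n+1$ consecutive vertices give an exceptional collection. For $g=12$ this is impossible, since the even cohomology of $X$ has rank~$4$.

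Let $g\le10$. If $A,B$ have ranks $r,r'$ and points $(\mu,q)$, $(\mu',q')$, then Riemann--Roch gives
\[
\frac{\chi(A,B)-\chi(B,A)}{2Nrr'}=\mu'q-\mu q'+e(B)-e(A),
\]
where $e(A):=\big(\ch_3(A)+c_1(A)\cdot\mathrm{td}_2(X)-d\big)/Nr$ depends only on $A$. If $\chi(B,A)=0$, then $\chi(A,B)=(v(A),v(B))$ by~\eqref{eq:rr}, and so
\[
e(B)-e(A)=\tfrac12(q+q')-\mu\mu'-\mu'q+\mu q'.
\]
Add these equalities for the pairs $(v_0,z)$ and $(z,v_1)$, and subtract the one for $(v_0,v_1)$. With $t=\mu_1-\mu_0$, the result is
\[
(1-t)\,\eta(z)+R(\mu(z)-\mu_0)=0,
\]
where $R$ is the polynomial~\eqref{eq:R} for $i=0$. But $R\ge0$ on $\RR$, because its discriminant is not positive. This contradicts $\eta(z)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:inequality}}]
Since $\chi(E,E)=Nr^2\eta(E)$, we must show that if $\eta(E)>0$ then $E$ is dominated by a Markov vector. Proposition~\ref{prop:dominate}, applied to the reflexive hull, shows that $E$ is dominated by a realized vector $z$. Choose $z$ of minimal rank. If $z$ is not Markov, then it is not dominated by a Markov vector, because such a vector would be realized and of smaller rank. So $z$ lies in an ear by Proposition~\ref{prop:descent}, contradicting Proposition~\ref{prop:ear}.
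\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:classification}}]
By Theorem~\ref{thm:existence}, (a) implies (b) and (d). Also (b) implies (c), since $\Ext^3(E,E)=\Hom(E,E(-1))^\vee$ vanishes for a simple bundle.

Put $v=v(E)$ and $F=E|_S$. Under (c), $F$ is spherical and
\[
\Ext^1(F,F(1))\cong\Ext^1(E,E(1))=0.
\]
Under (d), choose $S$ containing a smooth curve section on which $E$ is semistable. Then $F$ is semistable. As $(v,v)=2$, we have $\gcd(r,d)=1$, so $F$ is stable and spherical. In both cases $E$ is stable, and by Proposition~\ref{prop:dominated} no spherical vector dominates $v$ except its translates. By Theorem~\ref{thm:inequality}, $v$ is a Markov vector, and Lemma~\ref{lem:mutation}(a) gives (a).
\end{proof}

\begin{remark}
Spherical bundles on $S$ need not extend to $X$ at all. For $g=6$, the spherical vector $(69,26,49)$ lies in the ear of the initial helix between the slopes $0$ and $\frac12$. An extension of the corresponding bundle would be stable, so by Proposition~\ref{prop:ear} it does not exist. Thus rigidity alone cannot give the extension step proposed in~\cite{Mu89}; compare the discussion in the introduction of~\cite{BKM}.
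\end{remark}

\section{Fano varieties of higher dimension}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:higher}}]
We prove by induction on $m$ that the slope gives the stated bijection, and that $\cHom(E_i,E_j)$ is ACM for any two bundles of a helix. For $m=3$ this follows from Theorems~\ref{thm:existence} and~\ref{thm:classification}, Proposition~\ref{prop:k3}(a) and Lemma~\ref{lem:acm}.

Let $m\ge4$. The class $H$ is very ample by~\cite{BKM2}, and a smooth $Y'\in|H|$ satisfies the hypotheses of the theorem. If $E$ is simple and $\cEnd(E)$ is ACM, the same holds for $E|_{Y'}$, so $\mu(E)$ is a Markov slope. As in Lemma~\ref{lem:mutation}(a), the restriction determines $E$.

Conversely, let $E'$ be the bundle on $Y'$ with a given Markov slope. Since $\dim Y'\ge3$, we have $H^2(Y',\cEnd(E')(k))=0$ for all $k$, so $E'$ extends to the formal completion of $Y$ along $Y'$. By Grothendieck's effective Lefschetz theorem \cite[Theorem~IV.1.5]{Ha}, every bundle on this completion comes from a Zariski neighborhood of $Y'$. Hence $E'$ extends to a reflexive sheaf $E$ on $Y$, locally free along $Y'$. By Lemma~\ref{lem:acm}, the reflexive sheaf $\cEnd(E)$ is ACM and locally free. A reflexive module over a regular local ring is free if its endomorphism module is free \cite[Theorem~4.4]{AG}. So $E$ is a vector bundle. It is stable, hence simple, because its restriction to $S$ is stable. Lemma~\ref{lem:acm} also shows that $\cHom(E_i,E_j)$ is ACM, which completes the induction.

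It follows that $\Ext^p(E_i,E_j)$ can be nonzero only for $p=0$ and $p=m$. By stability and Serre duality, the first case requires $\mu_i\le\mu_j$, and the second requires $\mu_j\le\mu_i-(m-2)$. This proves the last claim of the theorem.
\end{proof}

\begin{remark}\label{rem:singular}
Let $Z\subset Y$ be a dimensionally transverse linear section of dimension $m'\ge3$, with arbitrary singularities. By the Koszul complex, $\cHom(E_i,E_j)|_Z$ is ACM, and the sections of its twists lift to $Y$. Serre duality on the Gorenstein scheme $Z$ then shows that any $n(m'-2)$ consecutive bundles of a helix restrict to a strong exceptional collection on $Z$. By~\cite[Theorem~1.1]{BKM2}, every prime Fano threefold of genus $7\le g\le10$ with factorial terminal singularities is such a section of a homogeneous variety. So these threefolds also carry an exceptional bundle of every Markov slope.
\end{remark}

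\begin{thebibliography}{BKM2}

\bibitem[AG]{AG} M.~Auslander, O.~Goldman, \emph{Maximal orders}, Trans. Amer. Math. Soc. 97 (1960).

\bibitem[BB]{BB} A.~Bayer, T.~Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank~1}, Duke Math. J. 166 (2017).

\bibitem[BKM]{BKM} A.~Bayer, A.~Kuznetsov, E.~Macr\`i, \emph{Mukai bundles on Fano threefolds}, arXiv:2402.07154.

\bibitem[BKM2]{BKM2} A.~Bayer, A.~Kuznetsov, E.~Macr\`i, \emph{Mukai models of Fano varieties}, arXiv:2501.16157.

\bibitem[BP]{BP} A.~Bondal, A.~Polishchuk, \emph{Homological properties of associative algebras: the method of helices}, Russian Acad. Sci. Izv. Math. 42 (1994).

\bibitem[CNY]{CNY} I.~Coskun, H.~Nuer, K.~Yoshioka, \emph{The cohomology of the general stable sheaf on a K3 surface}, Adv. Math. 426 (2023).

\bibitem[DL]{DL} J.-M.~Dr\'ezet, J.~Le~Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\mathbb P_2$}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

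\bibitem[Fe]{Fe} S.~Feyzbakhsh, \emph{An effective restriction theorem via wall-crossing and Mercat's conjecture}, Math. Z. 301 (2022).

\bibitem[Go]{Go} V.~Golyshev, \emph{Classification problems and mirror duality}, in: Surveys in geometry and number theory, London Math. Soc. Lecture Note Ser. 338, 2007.

\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[Hu]{Hu} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.

\bibitem[HL]{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[IW]{IW} O.~Iyama, M.~Wemyss, \emph{Maximal modifications and Auslander--Reiten duality for non-isolated singularities}, Invent. Math. 197 (2014).

\bibitem[Ku]{Ku} A.~Kuznetsov, \emph{Derived categories of the Fano threefolds $V_{12}$}, Math. Notes 78 (2005).

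\bibitem[La]{La} R.~Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986).

\bibitem[Li]{Li} C.~Li, \emph{Stability conditions on Fano threefolds of Picard number one}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Mc]{Mc} G.~McShane, \emph{Simple geodesics and a series constant over Teichm\"uller space}, Invent. Math. 132 (1998).

\bibitem[Mu1]{Mu87} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces.~I}, in: Vector bundles on algebraic varieties (Bombay, 1984), 1987.

\bibitem[Mu2]{Mu89} S.~Mukai, \emph{Biregular classification of Fano 3-folds and Fano manifolds of coindex~3}, Proc. Nat. Acad. Sci. USA 86 (1989).

\bibitem[No]{No} D.~Nogin, \emph{Helices on some Fano threefolds: constructivity of semiorthogonal bases of $K_0$}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994).

\bibitem[NV]{NV} A.~Nordskova, M.~Van den Bergh, \emph{Groups generated by spherical twists on K3 surfaces and full exceptional collections on Fano threefolds}, arXiv:2412.06023.

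\bibitem[Po]{Po} A.~Polishchuk, \emph{Simple helices on Fano threefolds}, Canad. Math. Bull. 54 (2011).

\bibitem[Ru]{Ru} A.~Rudakov, \emph{The Markov numbers and exceptional bundles on $\mathbb P^2$}, Math. USSR-Izv. 32 (1989).

\bibitem[Ta]{Ta} H.~Tanaka, \emph{Mukai bundles and Brill--Noether generality for prime Fano threefolds in positive characteristic}, arXiv:2608.21260.

\end{thebibliography}

\end{document}
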